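\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cT}{{\cal T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}

\title{The random-field Ising model orders on every transient transitive graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{Key words: Random-field Ising model, Potts model,
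isoperimetric dimension, transitive graph, Peierls argument, graph
containers.}
\footnotetext{Mathematics Subject Classifications: 60K35, 82B44, 05C63.}

\begin{abstract}
Imry and Ma predicted that a weak random field leaves a ferromagnet
ordered whenever the boundary of a large domain is much bigger than
the square root of its volume. We prove this for graphs of bounded
degree with no assumption of symmetry or growth: if the isoperimetric
dimension exceeds $2$, then the random-field Ising and Potts models
have long-range order at weak disorder and low temperature. The value
$2$ cannot be lowered. As a consequence, the random-field Ising model
on an infinite vertex-transitive graph has a phase transition if and
only if simple random walk on the graph is transient. The contour
estimate behind the Peierls argument in $\Z^d$ is false in this
generality. We replace contours by a smaller family of sets, which
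can be approximated cheaply at every scale, and we construct the
approximations by sparse random sampling in the spirit of
Sapozhenko's enumeration method.
\end{abstract}

\newpage

\section{Introduction and statement of the result} \label{sec-intro}

The random-field Ising model is the basic example of a ferromagnet
with frozen impurities. Neighbouring spins prefer to agree, while
each spin is also pulled in a direction of its own, chosen at random
once and for all. In this paper we ask on which graphs the first
effect can win.

Let $G=(V,E)$ be an infinite connected graph with all degrees at most
$\Delta$. Fix an integer $q\geq 2$, and let
$h=(h_{x,b}:x\in V,\,b\in\Z_q)$ be independent standard Gaussian
variables. For a finite $\Lambda\subseteq V$ and a colour $b\in\Z_q$,
the {\em random-field Potts model} in $\Lambda$ with boundary colour
$b$ is the probability measure
$$
\mu^b_{\Lambda,h}(\sigma)=\frac{1}{Z^b_\Lambda(h)}
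\exp\Bigg\{\beta\sum_{xy\in E:\,\{x,y\}\cap\Lambda\neq\emptyset}
{\bf 1}_{\{\sigma_x=\sigma_y\}}
+\beta\eps\sum_{x\in\Lambda}h_{x,\sigma_x}\Bigg\}
$$
on those $\sigma:V\rightarrow\Z_q$ which equal $b$ off $\Lambda$.
Here $\beta>0$ is the inverse temperature, $\eps>0$ is the strength
of the disorder and $Z^b_\Lambda(h)$ is the normalizing constant. The
case $q=2$ is the {\em random-field Ising model}. A {\em Gibbs
measure} for $h$ is a probability measure on $\Z_q^V$ whose
conditional distribution in each finite $\Lambda$, given the colours
outside, is proportional to the same exponential. We say that the
model {\em has a phase transition} on $G$ if for some $\beta,\eps>0$
there is almost surely more than one Gibbs measure.

Write $\partial A$ for the set of edges with exactly one end in $A$.
Imry and Ma \cite{ImryMa} reasoned that recolouring a domain $A$
costs about $|\partial A|$ and gains about $\eps|A|^{1/2}$ from the
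field, so that order should survive in $\Z^d$ exactly when $d>2$. For
$d\geq3$ this was proved by Imbrie \cite{Imbrie} at zero temperature
and by Bricmont and Kupiainen \cite{BricmontKupiainen} at low
temperature, and Aizenman and Wehr \cite{AizenmanWehr} proved
uniqueness for $d=2$. Ding and Zhuang \cite{DingZhuang} found a short
proof of order which also covers the Potts model. It rests on a
coarse-graining of lattice contours due to Chalker \cite{Chalker} and
to Fisher, Fr\"ohlich and Spencer \cite{FFS}. Ding, Liu and Xia
\cite{DingLiuXia} then treated the Ising model on $\Z^d$, $d\geq3$,
at every temperature below the critical one. Order is also known on
regular trees \cite{BleherRuizZagrebnov} and for long-range
interactions on $\Z^d$, $d\geq 3$ \cite{AffonsoBissacotMaia}.

Without the field, the corresponding question for general graphs is
equivalent to asking whether the percolation threshold is less than
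$1$, a problem raised by Benjamini and Schramm
\cite{BenjaminiSchramm}. It was answered for transitive graphs by
Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}. Easo,
Severo and Tassion \cite{EasoSeveroTassion} gave a second proof by
bounding the number of minimal cutsets in uniformly transient graphs,
and Hartarsky, Severo and Teixeira \cite{HST} have recently derived
percolation from isoperimetry even in weighted graphs. These results
do not decide what happens in a random field. The probability that
the field outweighs the boundary of a given $A$ is roughly
$\exp\{-c|\partial A|^2/(\eps^2|A|)\}$, and in an amenable graph this
is too large to be summed over exponentially many cutsets. Nor can
one pass to a convenient subgraph, since Griffiths' inequalities fail
for fields of mixed sign. To our knowledge it has remained open which
transitive graphs have a phase transition, with no amenable Cayley
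graph of superpolynomial growth having been treated.

We settle this by showing that the inequality of Imry and Ma is by
itself enough. Our hypothesis is that for some $\kappa>0$ and
$\alpha\in(1/2,1)$,
\begin{equation} \label{iso}
|\partial A|\geq\kappa|A|^{\alpha}\quad\mbox{for all finite }A\subseteq V.
\end{equation}
Writing $\alpha=1-1/d$, this says that $G$ has {\em isoperimetric
dimension} greater than $2$.

\begin{thm} \label{thm-main}
Suppose that $G$ satisfies (\ref{iso}). There are
$\beta_0,\eps_0,c>0$, depending only on $\Delta$, $\kappa$, $\alpha$
and $q$, such that for $\beta\geq\beta_0$ and $0<\eps\leq\eps_0$ the
following holds. For every finite $\Lambda\subseteq V$ and every
$o\in\Lambda$,
\begin{equation} \label{main-bound}
\PP\left(\mu^0_{\Lambda,h}(\sigma_o\neq0)>e^{-c\beta}\right)\leq e^{-c/\eps^2}.
\end{equation}
Moreover, there is almost surely more than one Gibbs measure.
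\end{thm}

The square lattice satisfies (\ref{iso}) with $\alpha=1/2$, so by
\cite{AizenmanWehr} the lower bound on $\alpha$ is best possible. For
transitive graphs we obtain a complete classification.

\begin{cor} \label{cor-transitive}
Let $G$ be an infinite, connected, locally finite, vertex-transitive
graph. The random-field Ising model has a phase transition on $G$ if
and only if simple random walk on $G$ is transient. In the transient
case the random-field Potts model has a phase transition for every
$q$.
\end{cor}

\noindent {\em Proof: }We use a standard dichotomy, which comes from
the theorems of Gromov, Trofimov and Varopoulos (see \cite[Sections 4
and 5]{Woess}). Either $G$ is transient and satisfies (\ref{iso})
with $\alpha=2/3$, or $G$ is recurrent and its balls satisfy
$|B(o,r)|\leq Kr^2$ for some $K$ and all $r\geq1$. Theorem
\ref{thm-main} deals with the first case. In the second we show that
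for $q=2$ and all $\beta,\eps>0$ the Gibbs measure is almost surely
unique. The argument is that of Aizenman and Wehr (see also
\cite{AizenmanPeled}), and is included because it is usually written
for $\Z^2$.

Fix $K'>3\Delta\sqrt K$. There are arbitrarily large balls $A$ with
$|\partial A|\leq K'|A|^{1/2}$. Otherwise $|B(o,r)|^{1/2}$ would
eventually increase by at least $K'/(3\Delta)$ with each unit of $r$,
contrary to the growth bound.

By the FKG inequality,
$\mu^0_{\Lambda,h}(\sigma_x=0)-\mu^1_{\Lambda,h}(\sigma_x=0)$
decreases to a limit $D_x(h)\in[0,1]$ as $\Lambda$ increases to $V$,
and the Gibbs measure is unique if every $D_x(h)$ vanishes. By
transitivity $m=\EE D_x$ does not depend on $x$. Taking
$\Lambda=B(x,r)$ approximates $D_x$ in $L^1$, uniformly in $x$, by a
function of the field in $B(x,r)$. So by Chebyshev's inequality the
average $\overline D_A$ of $D_x$ over $x\in A$ tends to $m$ in
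probability as $|A|\rightarrow\infty$. Let $h^t$ be obtained from $h$
by adding $t|A|^{-1/2}$ to $h_{x,0}$ for all $x\in A$. The density of
the law of $h^t$ with respect to that of $h$ has second moment
$e^{t^2}$. By the Cauchy--Schwarz inequality,
$\EE\overline D_A(h^t)\rightarrow m$ for each fixed $t$.

For $\Lambda\supseteq A$ put
$\Phi(t)=\beta^{-1}\ln(Z^0_\Lambda(h^t)/Z^1_\Lambda(h^t))$. Deleting
the interactions along $\partial A$ changes $\Phi(t)$ by at most
$|\partial A|$ and makes it independent of $t$. Hence
$\Phi(t)-\Phi(0)\leq2|\partial A|$. On the other hand
$\Phi'(t)\geq\eps|A|^{1/2}\overline D_A(h^t)$. For the balls chosen
above, and any $t_0>0$, it follows that
$$
\eps\int_0^{t_0}\EE\overline D_A(h^t)\,dt\leq2K'.
$$
Letting $|A|\rightarrow\infty$ gives $\eps t_0m\leq2K'$ for all
$t_0$, and so $m=0$. \qed

\begin{remark} \label{rem-fails}
Call a finite connected set $S\ni o$ a contour set if
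$V\setminus S$ has no finite component. The geometric input to
\cite{DingZhuang} is that in $\Z^d$, $d\geq3$, the expected maximum
of $\sum_{x\in S}h_{x,0}$ over contour sets with $|\partial S|\leq n$
is $O(n)$. This is false in every amenable Cayley graph of
exponential growth. Indeed, let $o$ be the identity, take a connected
$A\ni o$ with $|A|/|\partial A|$ large, and put $n=|\partial A|$. For
each $g\in B(o,n)$ join $gA$ to $o$ by a geodesic and fill in the
finite components of the complement. The resulting contour set has
boundary $O(n)$, so it has $O(n^{3/2})$ vertices and meets only
polynomially many translates of $A$. We can therefore choose greedily
$e^{\Omega(n)}$ of these sets, any two of which differ in at least
$|A|$ vertices. By Sudakov's inequality the expected maximum is
$\Omega(\sqrt{n|A|})$, which is not $O(n)$.
\end{remark}

In view of Remark \ref{rem-fails} we do not recolour a contour set.
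We recolour instead a set $T$ whose boundary lies mostly, but not
entirely, between different colours. This freedom allows $T$ to be
drawn from a family that is small at every scale. Write $A\oplus B$
for the symmetric difference of $A$ and $B$, and define the {\em
diameter} of a family of sets to be the largest value of
$|A\oplus B|$ among its members. Set
$$
\gamma=\frac{1-\alpha}{\alpha},\quad\mbox{so that}\quad
0<\gamma<1\quad\mbox{and}\quad\frac1\alpha=1+\gamma.
$$

\begin{thm} \label{thm-approx}
Suppose that $G$ satisfies (\ref{iso}), and let $0<\eta\leq1/4$.
There is $C=C(\Delta,\kappa,\alpha,\eta)$ such that for every finite
$\Lambda\subseteq V$ and $o\in\Lambda$ there are families
$\cT_1,\cT_2,\ldots$ of subsets of $\Lambda$ with the following
properties.
\begin{itemize}
\item[(a)] Whenever $o\in S\subseteq\Lambda$, there are $j\geq1$ and
$T\in\cT_j$ with
$$
|\partial T\cap\partial S|\geq2^{j-2}\quad\mbox{and}\quad
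|\partial T\setminus\partial S|\leq\eta2^j.
$$
\item[(b)] We have $|\cT_j|\leq\exp\{C2^j\}$, and
$|T|\leq C2^{j+\gamma j}$ for all $T\in\cT_j$.
\item[(c)] For $1\leq k\leq j$, the family $\cT_j$ can be partitioned
into at most $\exp\{Ck^52^{j-k}\}$ classes, each of diameter at most
$C2^{j+\gamma k}$.
\end{itemize}
\end{thm}

Section \ref{sec-proof} is devoted to this purely combinatorial
statement. We first deduce Theorem \ref{thm-main} from it, using Ding
and Zhuang's device of permuting the field along with the colours.

\medskip

\noindent {\em Proof of Theorem \ref{thm-main}: }Take $\eta=1/(8q)$
and write $Z=Z^0_\Lambda$. For $T\subseteq\Lambda$ and $a\in\Z_q$,
let $\sigma^{T,a}$ and $h^{T,a}$ agree with $\sigma$ and $h$ off $T$,
and for $x\in T$ set $\sigma^{T,a}_x=\sigma_x+a$ and
$h^{T,a}_{x,b}=h_{x,b-a}$. The pairs $(\sigma,h)$ and
$(\sigma^{T,a},h^{T,a})$ have the same field term. Define
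$$
X_{T,a}=\beta^{-1}\ln\big(Z(h^{T,a})/Z(h)\big).
$$

Suppose that $\sigma_o\neq0$, and apply (a) to
$S=\{x:\sigma_x\neq0\}$. Each edge of $\partial T\cap\partial S$ has
ends of different colours in $\sigma$, and is monochromatic in
$\sigma^{T,a}$ for exactly one $a\neq0$. Edges outside $\partial T$
do not change their status. So for some $a$, the number of
monochromatic edges increases by at least
$2^{j-2}/(q-1)-\eta2^j\geq\eta2^j$. For fixed $j$, $T$ and $a$ the
map $\sigma\mapsto\sigma^{T,a}$ is injective, so the configurations
with such an increase have $\mu^0_{\Lambda,h}$-measure at most
$\exp\{-\beta\eta2^j+\beta X_{T,a}\}$. Consequently, if
\begin{equation} \label{good-field}
X_{T,a}\leq\eta2^{j-1}\quad\mbox{for all $j\geq1$, $T\in\cT_j$ and $a\in\Z_q$},
\end{equation}
then (b) gives, for large $\beta$,
$$
\mu^0_{\Lambda,h}(\sigma_o\neq0)\leq
\sum_{j\geq1}q\exp\{C2^j-\beta\eta2^{j-1}\}\leq e^{-c\beta}.
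$$

To estimate the probability of (\ref{good-field}), fix $a$ and
distinct $T,T'\subseteq\Lambda$, and condition on the field off
$T\oplus T'$. Then $h^{T,a}$ and $h^{T',a}$ have the same conditional
law, so $X_{T,a}-X_{T',a}$ has conditional mean $0$. The derivative
of $\beta^{-1}\ln Z(h)$ in $h_{x,b}$ is
$\eps\mu^0_{\Lambda,h}(\sigma_x=b)$, so $X_{T,a}-X_{T',a}$ is a
$2\eps|T\oplus T'|^{1/2}$-Lipschitz function of the remaining
variables. An $L$-Lipschitz function of independent standard
Gaussians exceeds its mean by $t>0$ with probability at most
$e^{-t^2/2L^2}$ (see \cite{BLM}), and therefore
\begin{equation} \label{increments}
\PP(X_{T,a}-X_{T',a}>t)\leq\exp\left\{-\frac{t^2}{8\eps^2|T\oplus T'|}\right\}.
\end{equation}

Fix $j$, and choose a representative of each class in (c). For
$T\in\cT_j$ and $1\leq k\leq j$, let $T_k$ represent the class of $T$
in the $k$th partition. Put $T_0=T$ and $T_{j+1}=\emptyset$. By (b)
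and (c), for $0\leq k\leq j$ the pair $(T_k,T_{k+1})$ takes at most
$\exp\{C'(k+1)^52^{j-k}\}$ values and satisfies
$|T_k\oplus T_{k+1}|\leq C'2^{j+\gamma k}$. If
$X_{T,a}>\eta2^{j-1}$ then, since $X_{\emptyset,a}=0$, there is a $k$
with $X_{T_k,a}-X_{T_{k+1},a}>\eta2^{j-2}/(k+1)^2$. For given $j$,
$k$ and $a$, the probability that this happens for some $T$ is, by
(\ref{increments}), at most
$$
\exp\left\{C'(k+1)^52^{j-k}-\frac{c'2^{j-\gamma k}}{\eps^2(k+1)^4}\right\}.
$$
Because $\gamma<1$, for small $\eps$ the first term in the exponent
is at most half the size of the second, uniformly in $j$ and $k$.
Also $2^{j-\gamma k}/(k+1)^4\geq2^{(1-\gamma)j}/(j+1)^4$, which is at
least a constant multiple of $j$. So (\ref{good-field}) fails with
probability at most
$\sum_{j\geq1}q(j+1)e^{-c''j/\eps^2}\leq e^{-c/\eps^2}$. This proves
(\ref{main-bound}).

We may assume that $e^{-c\beta_0}$ and $e^{-c/\eps_0^2}$ are at most
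$1/3$. Take finite sets $\Lambda_n$ increasing to $V$. By
(\ref{main-bound}), the symmetry between the colours and Fatou's
lemma, with probability at least $1/3$ there are infinitely many $n$
for which $\mu^b_{\Lambda_n,h}(\sigma_o=b)\geq2/3$ for both $b=0$ and
$b=1$. Subsequential limits then give two different Gibbs measures.
Altering the field at finitely many vertices reweights the Gibbs
measures bijectively, so non-uniqueness is a tail event and has
probability $1$. \qed

\section{Proof of Theorem \ref{thm-approx}} \label{sec-proof}

\subsection{Overview of the proof}

Our argument resembles the method of approximation introduced by
Sapozhenko \cite{Sapozhenko}, in the form used by Galvin
\cite{Galvin} to count balanced $3$-colourings of regular bipartite
graphs. There, sets with a given boundary size are too numerous for a
union bound. They are grouped according to an approximation that can
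be read off from a sparse sample, and the expansion of the graph
makes the approximations affordable. We too group sets by approximations, with
two differences. Our expansion (\ref{iso}) deteriorates as the sets
grow, and we need approximations of every accuracy. So each
approximation has to be built from the previous one.

The sampling step is Lemma \ref{lem-sample}. It says that a set with
boundary $n$ is determined, up to $O(nm^{1-\alpha})$ vertices, by its
trace on a sample of density $1/m$. Its proof adapts the usual
sampling proof of packing bounds for set systems (see {\em e.g.}
\cite{Haussler}). If a slightly coarser approximation is already
known, then only $O(n/m^\alpha)$ sample points need to be corrected.
The difficulty is to say where these points are. Remark
\ref{rem-fails} shows that for contour sets this can be very
expensive.

We therefore write $S$ as a symmetric difference of {\em atoms}, sets
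which cannot profitably be split. Decompositions of this type are
familiar from network routing \cite{Racke}, and a notion of cohesion
for cutsets also plays a part in \cite{HST}. Using ball growing as in
\cite{LeightonRao}, but in a metric adapted to the scale, we show
that atoms are thick (Lemma \ref{lem-thick}). Roughly, each vertex
has $m$ companions on its own side of the atom inside a fixed set of
only $\exp\{O(\ln^4m)\}$ vertices. It follows that each correction
can be located with a number of bits polylogarithmic in $m$.

A single atom may not satisfy (a), because its boundary may be
cancelled by those of other atoms. We start from an atom containing
$o$ and add neighbouring atoms, generation by generation, for as long
as this doubles the total boundary. When the process stops, (a)
holds. The doubling means that all but the last $k$ generations
account for a proportion at most $2^{-k}$ of the boundary, and this
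allows us to assemble the approximations of the individual atoms.

\subsection{The proof}

Fix $\Lambda$, $o$ and $\eta$. Constants denoted by $C$ may change
from line to line, while $C_1$, $C_2$ and $C_3$ are fixed. All of
them depend only on $\Delta$, $\kappa$, $\alpha$ and $\eta$. We will
use the identity $\partial(A\oplus B)=\partial A\oplus\partial B$. We
will also use the fact that for real $s\geq1$ the number of multisets
of size at most $s$ drawn from a set of size $N$ is
\begin{equation} \label{binomial}
\binom{N+\lfloor s\rfloor}{\lfloor s\rfloor}\leq\big(e(1+N/s)\big)^s.
\end{equation}

For $s\geq1$ put
$$
w(s)=1+\eta-\frac{\eta}{1+\ln s},
$$
an increasing function with values in $[1,1+\eta)$. For non-empty
$P\subseteq\Lambda$ let $\cost(P)=|\partial P|\,w(|\partial P|)$, and
let $\cost(\emptyset)=0$. A non-empty $P\subseteq\Lambda$ is an {\em
atom} if
\begin{equation} \label{atom}
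\cost(P)\leq\cost(A)+\cost(P\oplus A)\quad\mbox{for all }A\subseteq\Lambda.
\end{equation}
Its {\em rank} is the integer $j\geq1$ with
$2^{j-1}\leq|\partial P|<2^j$. By (\ref{iso}), an atom of rank $j$
satisfies
\begin{equation} \label{volume}
|P|\leq(2^j/\kappa)^{1/\alpha}\leq C2^{j+\gamma j}.
\end{equation}

A {\em $j$-molecule} consists of a finite family of atoms
$(P_i)_{i\in I}$, a {\em root} $x_i\in P_i$ for each $i$, and a chain
$\{i_0\}=I_0\subseteq I_1\subseteq\cdots\subseteq I_r=I$, subject to
two conditions.
\begin{itemize}
\item[(M1)] We have $x_{i_0}=o$. For $1\leq t\leq r$, each
$i\in I_t\setminus I_{t-1}$ has a {\em parent} $i'\in I_{t-1}$ such
that $x_i$ is an end of an edge of $\partial P_{i'}$.
\item[(M2)] For $0\leq t\leq r$ we have
$\sum_{i\in I_t}|\partial P_i|<2^{j-(r-t)}$.
\end{itemize}
We set $I_t=\emptyset$ for $t<0$. Let $\cT_j$ be the family of all
sets $\bigoplus_{i\in I}P_i$ that arise from $j$-molecules.

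\begin{prop} \label{prop-a}
The families $\cT_j$ satisfy (a).
\end{prop}

\noindent {\em Proof: }Among all expressions
$S=P_1\oplus\cdots\oplus P_N$ with non-empty $P_i\subseteq\Lambda$
and arbitrary $N$, choose one of least total cost. (A minimum exists
because $\Lambda$ is finite and each term costs at least $1$.) Each
$P_i$ is then an atom. For a set of indices $J$, write
$P_J=\bigoplus_{i\in J}P_i$ and $n(J)=\sum_{i\in J}|\partial P_i|$.
Replacing the terms indexed by $J$ with the single term $P_J$ cannot
lower the cost, so $n(J)\leq(1+\eta)|\partial P_J|$. Hence
\begin{equation} \label{cancel}
n(J)-|\partial P_J|\leq\eta\,n(J).
\end{equation}

Choose $i_0$ with $o\in P_{i_0}$ and let $I_0=\{i_0\}$. Let $I_{t+1}$
consist of those $i$ for which $\partial P_i$ shares an edge with
$\partial P_{i'}$ for some $i'\in I_t$. When an index $i\neq i_0$
first appears, take as $x_i$ the end in $P_i$ of such an edge. Let
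$r$ be the least $t$ with $n(I_{t+1})\leq2n(I_t)$, and define $j$ by
$2^{j-1}\leq n(I_r)<2^j$. Then $I_0,\ldots,I_r$ give a $j$-molecule,
so $T=P_{I_r}$ belongs to $\cT_j$.

Consider an edge of $\partial T\setminus\partial S$. It lies in
$\partial P_i$ for some $i\in I_r$, so every index $i$ for which it
lies in $\partial P_i$ belongs to $I_{r+1}$. The number of these
indices is even, because the edge is not in $\partial S$. The edge
thus contributes at least $2$ to the left side of (\ref{cancel}) with
$J=I_{r+1}$, and no edge contributes negatively. So
$$
|\partial T\setminus\partial S|\leq\eta\,n(I_{r+1})/2\leq\eta\,n(I_r)\leq\eta2^j.
$$
Applying (\ref{cancel}) with $J=I_r$ now gives
$|\partial T\cap\partial S|\geq(1-2\eta)n(I_r)\geq2^{j-2}$. \qed

\medskip

For (b) and (c) we need approximations of single atoms. Let
$\cA(x,j)$ be the family of atoms of rank $j$ that contain $x$. Let
$R_k(x)$ consist of $x$ and all vertices that lie in, or are adjacent
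to, a member of $\cA(x,1)\cup\cdots\cup\cA(x,k)$.

\begin{lemma} \label{lem-main}
For all $x\in V$ and $k\geq1$,
\begin{equation} \label{reach}
|R_k(x)|\leq\exp\{Ck^4\}.
\end{equation}
Furthermore, for all $x$ and $j$ there are partitions $\cQ_k(x,j)$ of
$\cA(x,j)$, $1\leq k\leq j+1$, such that $\cQ_{j+1}(x,j)$ has at most
one class and the following hold.
\begin{itemize}
\item[(i)] Each class of $\cQ_k(x,j)$ has diameter at most
$C_22^{j+\gamma k}$.
\item[(ii)] For each class $\cC$ of $\cQ_k(x,j)$ there is a set
$U_k(\cC)$ of at most $2^j\exp\{C_3k^4\}$ vertices which, for all
$P,P'\in\cC$, contains $P\oplus P'$ and both ends of every edge of
$\partial P$.
\item[(iii)] For $k\leq j$, each class of $\cQ_{k+1}(x,j)$ is a union
of at most $\exp\{Ck^42^{j-k}\}$ classes of $\cQ_k(x,j)$.
\end{itemize}
\end{lemma}

We postpone the proof and finish that of Theorem \ref{thm-approx}.
Given a $j$-molecule, let $j_i$ be the rank of $P_i$. By (M2),
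\begin{equation} \label{sizes}
j_i\leq j,\qquad\sum_{i\in I}2^{j_i}\leq2^{j+1}\qquad\mbox{and}\qquad
|I_{r-k}|<2^{j-k}\quad(k\geq0).
\end{equation}
For $1\leq k\leq j+1$ the {\em $k$-code} of the molecule has two
parts. The first is the set $X_k=\{o\}\cup\{x_i:i\in I_{r-k}\}$. The
second is the multiset of triples $(x_i,j_i,\cC_i)$, taken over those
$i$ with $j_i\geq k$, where $\cC_i$ is the class of $P_i$ in
$\cQ_k(x_i,j_i)$. By (\ref{sizes}), all $j$-molecules have the same
$(j+1)$-code.

Fix $k\leq j$ and a $(k+1)$-code. We first find a small set that
contains every root of every molecule with this code. Let $Y_0$ be
the union of $X_{k+1}$ and the sets $U_{k+1}(\cC_i)$ belonging to the
triples of the code, and let $Y_{t+1}=\bigcup_{y\in Y_t}R_k(y)$. We
claim that
$$
x_i\in Y_t\quad\mbox{for all }i\in I_{r-k-1+t}\qquad(0\leq t\leq k+1).
$$
This is clear for $t=0$, and also for $i=i_0$. Suppose that it holds
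for some $t\leq k$, and let $i\in I_{r-k+t}$ with $i\neq i_0$. The
parent $i'$ of $i$ lies in $I_{r-k-1+t}$. If $j_{i'}\geq k+1$ then
$x_i\in Y_0$ by (ii). Otherwise
$x_i\in R_k(x_{i'})\subseteq Y_{t+1}$. This proves the claim. So all
the roots lie in $Y=Y_{k+1}$, and (\ref{reach}), (ii) and
(\ref{sizes}) give
$$
|Y|\leq2^j\exp\{Ck^5\}.
$$

Now we count the $k$-codes of molecules with the given $(k+1)$-code.
The set $X_k$ is a subset of $Y$ of size at most $2^{j-k+1}$. The
triples with $j_i=k$ number at most $2^{j-k+1}$, and by (iii) each is
one of at most $|Y|\exp\{Ck^4\}$ possibilities. By (\ref{binomial}),
these two items can be chosen in at most $\exp\{Ck^52^{j-k}\}$ ways.
The triples with $j_i>k$ are refinements of those already known, and
by (iii) and (\ref{sizes}) they can be chosen in at most
$\prod_i\exp\{Ck^42^{j_i-k}\}\leq\exp\{2Ck^42^{j-k}\}$ ways.
Multiplying over the levels from $j$ down to $k$, we find that the
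total number of $k$-codes is at most
\begin{equation} \label{codes}
\exp\Bigg\{C\sum_{l=k}^jl^52^{j-l}\Bigg\}\leq\exp\{C'k^52^{j-k}\}.
\end{equation}

Suppose that two molecules have the same $k$-code. Their atoms of
rank at least $k$ can be paired so that partners lie in a common
class. By (i) and (\ref{sizes}), the sizes of the symmetric
differences of partners add up to at most $2C_22^{j+\gamma k}$. By
(\ref{volume}) and (\ref{sizes}), the sizes of the remaining atoms
add up to at most $C2^{j+\gamma k}$. So the two corresponding members
of $\cT_j$ differ in at most $C2^{j+\gamma k}$ vertices. Choosing one
molecule for each member of $\cT_j$ and grouping by $k$-code, we
obtain (c) from (\ref{codes}).

The $1$-code has a triple for every atom, and by (ii) a class of
$\cQ_1(x_i,j_i)$ has at most $\exp\{C2^{j_i}\}$ members. With
(\ref{sizes}) and (\ref{codes}) this gives
$|\cT_j|\leq\exp\{C2^j\}$. The bound on $|T|$ follows from
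(\ref{volume}) and (\ref{sizes}). So (b) holds, and Theorem
\ref{thm-approx} is reduced to Lemma \ref{lem-main}.

\medskip

The first ingredient of Lemma \ref{lem-main} is the sampling step,
which applies to arbitrary sets. We write $\binom{N}{\leq s}$ for the
number of subsets of size at most $s$ in a set of size $N$.

\begin{lemma} \label{lem-sample}
Let $\cC$ be a non-empty family of subsets of $\Lambda$ of diameter
at most $D$, and let $U$ be a finite set of vertices. Suppose that
$|\partial P|\leq n$ and $P\oplus P'\subseteq U$ for all
$P,P'\in\cC$. Then for every real $m\geq1$, the family $\cC$ can be
partitioned into at most $2\binom{|U|}{\leq4D/m}$ classes of diameter
at most $16C_1nm^{1-\alpha}$, where $C_1$ depends only on $\kappa$
and $\alpha$.
\end{lemma}

\noindent {\em Proof: }Fix an integer $K$ with $K^{1-\alpha}\geq4$,
and put $C_1=8K^2/\kappa$ and $L=4C_1nm^{1-\alpha}$. Let $\cP$ be a
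maximal subfamily of $\cC$ in which any two sets differ in more than
$2L$ vertices. Assigning each member of $\cC$ to a closest member of
$\cP$ gives classes of diameter at most $4L$. It remains to bound
$|\cP|$.

Choose $P$ uniformly from $\cP$, and let $d(x,y)$ be the probability
that exactly one of $x$ and $y$ lies in $P$. This is a pseudometric
on $V$ that takes finitely many values, and
$\sum_{xy\in E}d(x,y)\leq n$. Let $r_i(x)$ be the least $r\geq 0$
such that at least $i$ vertices $y$ satisfy $d(x,y)\leq r$. Then
$r_1=0$, and every $r_i$ vanishes off $\Lambda$ because
$V\setminus\Lambda$ is infinite. Put $M_i=\sum_xr_i(x)$. We claim
that
\begin{equation} \label{radii}
M_i\leq C_1ni^{1-\alpha}\quad\mbox{for all }i\geq1.
\end{equation}

Fix $i$, let $l=Ki$, and for $z\in V$ define
$$
f_z(x)=\max\{r_l(z)/2-d(z,x),\,0\}.
$$
The support of $f_z$ has fewer than $l$ vertices. Applying
(\ref{iso}) to the level sets of $f_z$ and integrating over the
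level, we get the second inequality in
\begin{equation} \label{tent}
i\left(\frac{r_l(z)}2-r_i(z)\right)\leq\sum_xf_z(x)
\leq\frac{l^{1-\alpha}}{\kappa}\sum_{xy\in E}|f_z(x)-f_z(y)|.
\end{equation}
The first follows from the definition of $r_i(z)$. A vertex $x$ lies
in the support of $f_z$ for fewer than $l$ values of $z$. For if
$z^*$ maximizes $r_l$ among these values, then each of them satisfies
$d(z,z^*)<r_l(z)/2+r_l(z^*)/2\leq r_l(z^*)$. Since
$|f_z(x)-f_z(y)|\leq d(x,y)$, it follows that
$\sum_z|f_z(x)-f_z(y)|\leq2l\,d(x,y)$. Summing (\ref{tent}) over $z$
now yields
$$
M_{Ki}\leq2M_i+\frac{4K}{\kappa}(Ki)^{1-\alpha}n.
$$
As $M_1=0$ and $K^{1-\alpha}\geq4$, induction gives
$M_i\leq(8K/\kappa)i^{1-\alpha}n$ whenever $i$ is a power of $K$.
Since $M_i$ is non-decreasing, (\ref{radii}) follows.

Independently of $P$, form a random set $R$ by including each vertex
independently with probability $1/m$. Let $\pi(x)$ be a point of $R$
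nearest to $x$ with respect to $d$, with ties broken by a fixed
enumeration of $V$. The probability that $d(x,\pi(x))>r_i(x)$ is at
most $(1-1/m)^i$. So $d(x,\pi(x))$ is stochastically dominated by
$r_N(x)$, where $N$ is geometric on $\{1,2,\ldots\}$ with mean $m$.
Put $P^*=\{x:\pi(x)\in P\}$. By (\ref{radii}) and Jensen's
inequality,
$$
\EE|P\oplus P^*|=\sum_x\EE\,d(x,\pi(x))\leq\EE M_N\leq C_1nm^{1-\alpha}=L/4.
$$
Fix $P_0\in\cC$. Then $\EE|(P\oplus P_0)\cap R|\leq D/m$. By Markov's
inequality there is a choice of $R$ for which at least half of the
members $P$ of $\cP$ satisfy both
$$
|P\oplus P^*|\leq L\quad\mbox{and}\quad|(P\oplus P_0)\cap R|\leq4D/m.
$$
The subset $(P\oplus P_0)\cap R$ of $U$ determines $P\cap R$, and
hence $P^*$. Two of these members that give the same subset therefore
differ in at most $2L$ vertices, and so are equal. Thus
$|\cP|\leq2\binom{|U|}{\leq4D/m}$. \qed

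\medskip

The second ingredient is the thickness of atoms, for which we need a
metric at each scale. For $k\geq1$, consider the sets $F\subseteq E$
such that every component of $G-F$ has at most $2^k$ vertices. Among
them choose $F_k$ with as few edges meeting $\Lambda$ as possible.
Write $E(A)$ for the set of edges with both ends in $A$. Then
\begin{equation} \label{optimal}
|F_k\cap E(A)|\leq|\partial A|\quad
\mbox{whenever $A\subseteq\Lambda$ and $|A|\leq2^k$},
\end{equation}
because $(F_k\setminus E(A))\cup\partial A$ is one of the sets under
consideration.

Let $\dist_k(x,y)$ be the least number of edges of $F_k$ on a path
from $x$ to $y$. This is a pseudometric, its balls induce connected
subgraphs of $G$, and a ball of radius $t$ has at most
$(\Delta2^{k+1})^{t+1}$ vertices. Put
$$
\delta_k=\frac{\eta}{15(1+\ln(\Delta2^k))^2},
$$
and let $\rho_k$ be the least integer with
$(1+\delta_k)^{\rho_k-1}>\Delta2^k$. Then $\rho_k\leq Ck^3$, and so
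\begin{equation} \label{balls}
|\{y:\dist_k(x,y)\leq2\rho_k+1\}|\leq\exp\{Ck^4\}.
\end{equation}
Let $B_k(x)=\{y:\dist_k(x,y)\leq\rho_k\}$. By the {\em sides} of a
set $P$ we mean $P$ and $V\setminus P$.

\begin{lemma} \label{lem-thick}
Let $P$ be an atom, let $x\in V$, and let $W$ be the side of $P$ that
contains $x$. Suppose that $B_k(x)\cap W$ is contained in $\Lambda$
and has at most $2^k$ vertices. Then more than half of the edges of
$\partial P$ have an end in $B_k(x)\cap W$. In particular,
$|\partial P|<\Delta2^{k+1}$.
\end{lemma}

\noindent {\em Proof: }For $0\leq t\leq\rho_k$ let
$A_t=\{y\in W:\dist_k(x,y)\leq t\}$, and let $a_t$ be the number of
edges between $A_t$ and $W\setminus A_t$. Such an edge has its ends
at distances $t$ and $t+1$ from $x$, and so belongs to $F_k$. Writing
$u_t=a_0+\cdots+a_{t-1}$, we see from (\ref{optimal}) that
$$
u_t\leq|F_k\cap E(A_t)|\leq|\partial A_t|\leq\Delta2^k.
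$$
If we had $a_t\geq\delta_k|\partial A_t|$ for all $t<\rho_k$, then we
would have $u_1\geq1$ and $u_{t+1}\geq(1+\delta_k)u_t$. This would
give $u_{\rho_k}>\Delta2^k$, which is impossible. So there is a $t$
for which $A=A_t$, $a=a_t$ and $s=|\partial A|$ satisfy
$a<\delta_ks$.

Let $n=|\partial P|$. Exactly $s-a$ edges of $\partial A$ lie in
$\partial P$, so $|\partial(P\oplus A)|=n-s+2a<n$. From (\ref{atom})
we get $nw(n)\leq sw(s)+(n-s+2a)w(n)$, and hence
$$
3a\geq2aw(n)\geq s\,(w(n)-w(s)).
$$
If $s\leq3n/4$, then
$$
w(n)-w(s)\geq w(4s/3)-w(s)\geq\frac{\eta}{5(1+\ln s)^2}\geq3\delta_k,
$$
contrary to $a<\delta_ks$. So $s>3n/4$, and therefore
$s-a>(1-\delta_k)3n/4>n/2$. \qed

\medskip

\noindent {\em Proof of Lemma \ref{lem-main}: }We begin with
(\ref{reach}). By (\ref{volume}) there is a positive integer
$l\leq Ck$ such that every atom $P$ of rank at most $k$ has at most
$2^l$ vertices. Let $x,y\in P$. By Lemma \ref{lem-thick}, each of
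$B_l(x)$ and $B_l(y)$ contains the end in $P$ of more than half of
the edges of $\partial P$. So these two balls meet, and
$\dist_l(x,y)\leq2\rho_l$. Thus $R_k(x)$ lies within distance
$2\rho_l+1$ of $x$, and (\ref{reach}) follows from (\ref{balls}).

We construct the partitions by downward induction on $k$. For $k=j+1$
there is a single class (if $\cA(x,j)\neq\emptyset$), and we take
$R_j(x)$ as its set $U_{j+1}$. Properties (i) and (ii) follow from
(\ref{volume}) and (\ref{reach}) if $C_2$ and $C_3$ are large. We fix
such a $C_2$ with $C_2\geq\max\{16C_1,1\}$. Two further lower bounds
on $C_3$ will appear below, and neither involves $C_3$ itself.

Let $k\leq j$, let $\cC$ be a class of $\cQ_{k+1}(x,j)$, and write
$U=U_{k+1}(\cC)$. Apply Lemma \ref{lem-sample} with
$$
n=2^j,\qquad D=C_22^{j+\gamma(k+1)}\qquad\mbox{and}\qquad m=2^{(1+\gamma)k}.
$$
Here $m^{1-\alpha}=2^{\gamma k}$ and $4D/m\leq8C_22^{j-k}$. By (ii)
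and (\ref{binomial}), this divides $\cC$ into at most
$\exp\{Ck^42^{j-k}\}$ subclasses, each of diameter at most
$C_22^{j+\gamma k}$. It remains to restore (ii).

If $2^{j-1}<\Delta2^{2k+1}$ then $j\leq Ck$. In this case we take the
subclasses as the classes of $\cQ_k(x,j)$, with $U_k=R_j(x)$. By
(\ref{reach}), (ii) holds if $C_3$ is large.

Suppose then that $2^{j-1}\geq\Delta2^{2k+1}$. Fix a subclass and a
member $P_1$ of it, and let $H$ be the set of ends of the edges of
$\partial P_1$, so that $|H|\leq2^{j+1}$. For the rest of the proof,
distances refer to $\dist_{2k}$, and $\rho=\rho_{2k}$. For each $P$
in the subclass choose a maximal set $Z(P)\subseteq P\oplus P_1$
whose points are at distance more than $\rho$ from $H$ and more than
$2\rho$ from one another.

Let $z\in Z(P)$, and let $W$ be the side of $P$ that contains $z$.
The ball $B_{2k}(z)$ is connected and avoids $H$, so it lies on one
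side of $P_1$. Every vertex of $B_{2k}(z)\cap W$ is thus on the same
side as $z$ of both $P$ and $P_1$. Consequently
$$
B_{2k}(z)\cap W\subseteq P\oplus P_1\subseteq\Lambda.
$$
Since $|\partial P|\geq\Delta2^{2k+1}$, Lemma \ref{lem-thick} shows
that $B_{2k}(z)\cap W$ has more than $2^{2k}$ vertices. The balls
around different points of $Z(P)$ are disjoint, and so
$$
|Z(P)|\leq2^{-2k}|P\oplus P_1|\leq C_22^{j-k}.
$$
Also $Z(P)\subseteq U$. By (\ref{binomial}), $Z(P)$ takes at most
$\exp\{Ck^42^{j-k}\}$ values. We split each subclass according to the
value of $Z(P)$, and take the resulting parts as the classes of
$\cQ_k(x,j)$. Then (i) and (iii) hold.

For the class on which $Z(P)=Z$, let $U_k$ be the set of vertices
within distance $2\rho+1$ of $H\cup Z$. By the maximality of $Z(P)$,
every vertex of $P\oplus P_1$ is within distance $2\rho$ of
$H\cup Z$. So $U_k$ contains $P\oplus P'$ for all $P$ and $P'$ in the
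class. An edge of $\partial P$ either lies in $\partial P_1$ or has
an end in $P\oplus P_1$, and in both cases its two ends lie in $U_k$.
Finally, (\ref{balls}) gives $|U_k|\leq(2+C_2)2^j\exp\{Ck^4\}$ with
$C$ independent of $C_3$. So (ii) holds if $C_3$ is large, and the
induction is complete. \qed

\begin{thebibliography}{99}

\bibitem{AffonsoBissacotMaia}
L. Affonso, R. Bissacot and J. Maia, Phase transitions in
multidimensional long-range random field Ising models,
arXiv:2307.14150.

\bibitem{AizenmanPeled}
M. Aizenman and R. Peled, A power-law upper bound on the correlations
in the 2D random field Ising model, {\em Comm. Math. Phys.} {\bf 372}
(2019), 865--892.

\bibitem{AizenmanWehr}
M. Aizenman and J. Wehr, Rounding effects of quenched randomness on
first-order phase transitions, {\em Comm. Math. Phys.} {\bf 130}
(1990), 489--528.

\bibitem{BenjaminiSchramm}
I. Benjamini and O. Schramm, Percolation beyond $\Z^d$, many
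questions and a few answers, {\em Electron. Comm. Probab.} {\bf 1}
(1996), 71--82.

\bibitem{BleherRuizZagrebnov}
P. Bleher, J. Ruiz and V. Zagrebnov, On the phase diagram of the
random field Ising model on the Bethe lattice, {\em J. Stat. Phys.}
{\bf 93} (1998), 33--78.

\bibitem{BLM}
S. Boucheron, G. Lugosi and P. Massart, {\em Concentration
Inequalities}, Oxford University Press, Oxford, 2013.

\bibitem{BricmontKupiainen}
J. Bricmont and A. Kupiainen, Phase transition in the 3d random field
Ising model, {\em Comm. Math. Phys.} {\bf 116} (1988), 539--572.

\bibitem{Chalker}
J. Chalker, On the lower critical dimensionality of the Ising model
in a random field, {\em J. Phys. C} {\bf 16} (1983), 6615--6622.

\bibitem{DingLiuXia}
J. Ding, Y. Liu and A. Xia, Long range order for three-dimensional
random field Ising model throughout the entire low temperature
regime, {\em Invent. Math.} {\bf 238} (2024), 247--281.

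\bibitem{DingZhuang}
J. Ding and Z. Zhuang, Long range order for random field Ising and
Potts models, {\em Comm. Pure Appl. Math.} {\bf 77} (2024), 37--51.

\bibitem{DGRSY}
H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin,
Existence of phase transition for percolation using the Gaussian free
field, {\em Duke Math. J.} {\bf 169} (2020), 3539--3563.

\bibitem{EasoSeveroTassion}
P. Easo, F. Severo and V. Tassion, Counting minimal cutsets and
$p_c<1$, arXiv:2412.04539.

\bibitem{FFS}
D. Fisher, J. Fr\"ohlich and T. Spencer, The Ising model in a random
magnetic field, {\em J. Stat. Phys.} {\bf 34} (1984), 863--870.

\bibitem{Galvin}
D. Galvin, Sampling $3$-colourings of regular bipartite graphs, {\em
Electron. J. Probab.} {\bf 12} (2007), 481--497.

\bibitem{HST}
I. Hartarsky, F. Severo and A. Teixeira, Weighted isoperimetry
implies percolation, arXiv:2609.07768.

\bibitem{Haussler}
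D. Haussler, Sphere packing numbers for subsets of the Boolean
$n$-cube with bounded Vapnik--Chervonenkis dimension, {\em J. Combin.
Theory Ser. A} {\bf 69} (1995), 217--232.

\bibitem{Imbrie}
J. Imbrie, The ground state of the three-dimensional random-field
Ising model, {\em Comm. Math. Phys.} {\bf 98} (1985), 145--176.

\bibitem{ImryMa}
Y. Imry and S.-K. Ma, Random-field instability of the ordered state
of continuous symmetry, {\em Phys. Rev. Lett.} {\bf 35} (1975),
1399--1401.

\bibitem{LeightonRao}
T. Leighton and S. Rao, Multicommodity max-flow min-cut theorems and
their use in designing approximation algorithms, {\em J. ACM} {\bf
46} (1999), 787--832.

\bibitem{Racke}
H. R\"acke, Minimizing congestion in general networks, {\em Proc.
IEEE FOCS '02}, 43--52.

\bibitem{Sapozhenko}
A. Sapozhenko, On the number of connected subsets with given
cardinality of the boundary in bipartite graphs, {\em Metody Diskret.
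Analiz.} {\bf 45} (1987), 42--70. (Russian)

\bibitem{Woess}
W. Woess, {\em Random Walks on Infinite Graphs and Groups}, Cambridge
University Press, Cambridge, 2000.

\end{thebibliography}
\end{document}
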